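\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\sR}{\mathsf R}
\newcommand{\sH}{\mathsf H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\rD}{\mathrm D}
\newcommand{\sx}{\mathsf x}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Concentration of the Height Function for Lozenge Tilings of Simply Connected Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider uniformly random lozenge tilings of a simply connected domain of diameter $n$, with arbitrary boundary heights. We show that the height at every vertex is sub-Gaussian with variance $O(\log n)$, and that its expectation lies within $O(\log^5 n)$ of the limit shape. The constants are absolute, and nothing is assumed about the arctic boundary.
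\end{abstract}

\maketitle

\section{Introduction}

A random lozenge tiling of a large domain is a random surface, and this surface lies close to a deterministic limit shape \cite{CKP}. The limit shape usually has flat frozen facets and a curved liquid part, which meet along the arctic boundary; see \cite{G}. In the liquid part the fluctuations should form a Gaussian free field \cite{KO}. On a domain of diameter $n$ one therefore expects the height at a point to have variance $O(\log n)$, and the whole surface to stay within $O(\log n)$ of the limit shape.

The known estimates for general domains are much weaker. The martingale argument of \cite{CEP} gives concentration around the mean on the scale $\sqrt{n\log n}$, and Aggarwal \cite{A} bounded the distance to the limit shape by $n(\log n)^{-c}$. Sharper results require structure. Nearly planar boundary data are treated in \cite{CMT}. Huang \cite[Theorem 1.1]{H1} obtained the error $n^\delta$ on strips, assuming among other things that the arctic boundary has at most one cusp. This was extended to polygons satisfying a technical assumption in \cite{AH}, and refined near cusps in \cite{HYZ}. Recently Huang \cite{H2} found uniform asymptotics for the inverse Kasteleyn matrix of polygons with connected liquid region, and proved convergence to the Gaussian free field. In these works the rescaled domain is fixed, and the analysis follows the geometry of its limit shape.

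We prove estimates that hold on every domain. The following is an informal version of Theorems \ref{t:fluct} and \ref{t:mean}.

\begin{thm}\label{t:informal}
For a uniformly random lozenge tiling of any simply connected domain of diameter $n$, with any boundary heights, the height function is with high probability within $O(\log n)$ of its expectation, and within $O(\log^5n)$ of its limit shape.
\end{thm}

Thus the height estimate of \cite{H1} holds with none of its hypotheses, and with $n^\delta$ replaced by $\log^5 n$. The fluctuation bound has the order predicted by the Gaussian free field. Two things are not proved here. We expect that $\log^5n$ can be replaced by $\log n$, but our method does not reach this. We also do not treat the second assertion of \cite{H1}, that the arctic boundary is within $n^{1/3+\delta}$ of its limit. That assertion does need hypotheses, since a single path in a strip fluctuates on the scale $n^{1/2}$.

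The fluctuation bound comes from an exact inequality: the number of tilings on one side of a row, divided by the Vandermonde determinant of the particles in that row, is log-submodular. This is a discrete Schwarz--Pick lemma. It adds a Coulomb energy to the known midpoint log-concavity of tiling counts \cite{Sh,LPP}, and the discrete Pr\'ekopa--Leindler inequality of \cite{KL,HKS} turns that energy into concentration.

To locate the mean we compare it with smooth supersolutions of the limit shape equation. Each supersolution defines a weighted ensemble of Bernoulli bridges, with weights like those of the T-graphs in \cite{K}, which we control by the oscillation theorem of Gantmacher and Krein. Local comparisons with a limit shape appear in \cite{CMT,A,AT}; ours is uniform as the slope approaches a frozen one. We then double the variables, as in the theory of viscosity solutions \cite{CIL,CS}. A logarithmic penalty forces the worst point to lie well inside the liquid region, so we never have to describe the arctic boundary. This step uses Serrin's planar Harnack argument \cite[Theorem 3.10]{GT} and a theorem of Savin \cite{Sa}.

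Section \ref{s:results} states the results, and Section \ref{s:vand} proves the fluctuation bound. Section \ref{s:burgers} collects facts about limit shapes. Section \ref{s:bridges} contains the comparison with supersolutions, and Section \ref{s:mean} locates the mean.

\subsection*{Notations}
The letters $C,c$ denote positive absolute constants, and $O(\cdot)$ and $\asymp$ involve only such constants. The results are trivial for bounded $n$, so in the proofs $n$ is large.

\section{Main Results}\label{s:results}

\subsection{Tilings and Height Functions}
The triangular lattice has vertices $(x,t)\in\mathbb Z^2$ and edges parallel to $e_1=(-1,0)$, $e_2=(0,-1)$, $e_3=(1,1)$. A \emph{domain} $\sR$ is the closed region bounded by a simple closed lattice path. A \emph{height function} is an integer function on its vertices whose increments along $-e_1$, $e_2$, $e_3$ lie in $\{0,1\}$. We extend it linearly to each triangle.

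The \emph{site} $s=(x,t)$ is the edge from $(x,t)$ to $(x+1,t)$. Let $w_s$ be the white triangle below it and $b_s$ the black triangle above it, and put
\[
s_l=(x-1,t-1),\quad s_r=(x,t-1),\quad s_L=(x,t+1),\quad s_R=(x+1,t+1).
\]
A site is a \emph{particle} if the height increases along it, and a \emph{hole} otherwise. The particles form non-intersecting Bernoulli walks. The tiling matches $w_s$ with $b_s$ if $s$ is a hole, and otherwise with $b_{s_l}$ or $b_{s_r}$, according to where the particle came from. The vertex $(x,t)$ has a \emph{left} site $(x-1,t)$, a \emph{right} site $(x,t)$, a \emph{bottom} site $(x-1,t-1)$ and a \emph{top} site $(x,t+1)$.

The model is invariant under the reflection $\sH(y)\mapsto-\sH(-y)$. After adding a linear function to $\sH$, it is also invariant under cyclic permutations of the $e_a$.

\subsection{Limit Shapes}
For a slope $\xi\in\mathbb R^2$ put $p_1=1+\xi\cdot e_1$, $p_2=\xi\cdot e_2$, $p_3=\xi\cdot e_3$, so that $p_1+p_2+p_3=1$. Let $\cT$ be the open triangle on which all $p_a>0$. A Lipschitz function is \emph{admissible} if its gradient lies in $\overline\cT$ almost everywhere. The surface tension is the concave function
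\[
\sigma(\xi)=-\frac1\pi\sum_{a=1}^3\int_0^{\pi p_a}\log(2\sin z)\,dz .
\]
The \emph{limit shape} with boundary values $\mathsf h$ is the unique maximizer $H^*$ of $\int_\sR\sigma(\nabla H)$ among admissible functions equal to $\mathsf h$ on $\partial\sR$ \cite{CKP,DS}. We do not rescale it.

\subsection{Main Results}
Let $\sR$ be a domain of diameter at most $n\geq2$, and let $\mathsf h$ be the restriction to $\partial\sR$ of a height function. Let $\sH$ be uniform among the height functions with boundary values $\mathsf h$, and put $m=\bE\sH$.

\begin{thm}\label{t:fluct}
For every vertex $v$ and every real $\tau$,
\[
\bE\, e^{\tau(\sH(v)-m(v))}\leq e^{C\tau^2\log n}.
\]
In particular $\operatorname{Var}\sH(v)\leq C\log n$.
\end{thm}

\begin{thm}\label{t:mean}
We have $|m-H^*|\leq C\log^5n$ on $\sR$.
\end{thm}

\begin{cor}
Let $\widetilde H^*$ be the limit shape on $\sR$ with any boundary values $\tilde h$. With probability at least $1-Cn^2e^{-cs^2/\log n}$,
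\[
\max_\sR|\sH-m|\leq s,\qquad \max_\sR|\sH-\widetilde H^*|\leq s+C\log^5n+\max_{\partial\sR}|\mathsf h-\tilde h|.
\]
\end{cor}

\begin{proof}
Use a union bound and the monotonicity of the limit shape in its boundary values. Monotonicity follows from uniqueness, by taking the minimum and maximum of two maximizers.
\end{proof}

The setting of \cite{H1} is the case where $\sR$ is a strip and $\widetilde H^*$ is the rescaled macroscopic limit shape.

\section{Comparison With the Vandermonde Determinant}\label{s:vand}

Let $G$ be the subgraph of the hexagonal lattice induced on the triangles of $\sR$ that are not matched across $\partial\sR$. Height functions correspond to perfect matchings of $G$, and $G$ contains every triangle enclosed by one of its cycles. A vertex is \emph{free} if its six triangles belong to $G$. The heights at all other vertices are deterministic.

Fix a free vertex $v$, say in the row $t=0$. A \emph{profile} is a function $\eta$ on the vertices of $\sR$ in this row, with increments in $\{0,1\}$ and with the deterministic values at non-free vertices. The number of height functions with profile $\eta$ is $Z_-(\eta)Z_+(\eta)$, where the factors count tilings below and above the row. Thus $Z_-(\eta)$ counts the perfect matchings of a graph $G_\eta$. It consists of the triangles of $G$ below the row, and a pendant vertex $b_s$ for each hole $s$ of $\eta$ with $w_s\in G$. Put
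\[
\Delta(\eta)=\prod_{x<y}(y-x),\qquad R(\eta)=Z_-(\eta)/\Delta(\eta),
\]
where the product is over the particles of $\eta$ adjacent to a free vertex.

An interval $I$ of free vertices is \emph{raisable} if the site $x$ at its left end is a hole and the site $y$ at its right end is a particle. Then $\eta+\one_I$ is the profile obtained by moving that particle from $y$ to $x$.

\begin{prop}\label{p:exchange}
Suppose $Z_-(\eta)>0$. Let $I_1,I_2$ be raisable intervals, disjoint or nested, with four distinct end sites. Then
\[
R(\eta)\,R(\eta+\one_{I_1}+\one_{I_2})\leq R(\eta+\one_{I_1})\,R(\eta+\one_{I_2}).
\]
\end{prop}

We first deduce Theorem \ref{t:fluct}, and then prove the proposition.

\subsection{Proof of Theorem \ref{t:fluct}}
We use \cite[Theorems 1.1 and 1.2]{HKS}. If nonnegative functions on $\mathbb Z^d$ satisfy
\[
f_1(x)f_2(y)\leq f_3\big(\lfloor\tfrac{x+y}2\rfloor\big)f_4\big(\lceil\tfrac{x+y}2\rceil\big)\quad\text{for all }x,y,
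\]
then $\sum f_1\sum f_2\leq\sum f_3\sum f_4$. The same holds with $x\wedge y$ and $x\vee y$ in place of the midpoints; this is the four functions theorem.

Let $\mu$ be the law of the profile. For finitely supported $D:\mathbb Z\to\mathbb Z$, put
\[
\mathcal E(D)=\sum_{j-i\geq2}c_{j-i}\Big\lfloor\frac{(D_i-D_j)^2}4\Big\rfloor,\qquad c_k=\log\frac{k^2}{k^2-1}\geq\frac1{k^2}.
\]

\begin{lem}\label{l:mid}
For all profiles $\eta,\eta'$,
\[
\mu(\eta)\mu(\eta')\leq e^{-2\mathcal E(|\eta-\eta'|)}\,\mu\big(\lfloor\tfrac{\eta+\eta'}2\rfloor\big)\,\mu\big(\lceil\tfrac{\eta+\eta'}2\rceil\big).
\]
\end{lem}

\begin{proof}
Height functions form a lattice, so the four functions theorem gives $\mu(\eta)\mu(\eta')\leq\mu(\eta\wedge\eta')\mu(\eta\vee\eta')$. We may therefore assume that $D=\eta'-\eta\geq0$ and $\mu(\eta)\mu(\eta')>0$.

Every profile between $\eta$ and $\eta'$ has $Z_->0$. Indeed, ordered tilings are joined by increasing flips, so $Z_->0$ along one chain of single raises from $\eta$ to $\eta'$. Any other chain is obtained by interchanging consecutive commuting raises, and Proposition \ref{p:exchange} shows that an interchange preserves positivity.

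Suppose $\max D\geq2$, and let $I$ be a component of $\{D=\max D\}$. Pass from $\eta$ to $\eta'-\one_I$ by raising the components of $\{D-\one_I\geq k\}$ one at a time, for $k=1,2,\dots$. Each of them contains $I$ or is disjoint from it, and none shares an end site with $I$. By Proposition \ref{p:exchange}, the ratio $R(\cdot+\one_I)/R(\cdot)$ does not increase along the way. Hence
\[
R(\eta)R(\eta')\leq R(\eta+\one_I)R(\eta'-\one_I).
\]
Iterating, we reach the two midpoints, whose difference is $D\bmod2$. By reflection, the same inequality holds for $Z_+/\Delta$.

It remains to compare the Vandermonde factors. Put $s_x=D_{x+1}-D_x$. Up to terms that depend only on $\eta+\eta'$,
\[
\log\Delta(\eta)\Delta(\eta')=\frac12\sum_{x<y}s_xs_y\log(y-x)=-\frac14\sum_{j-i\geq2}c_{j-i}(D_i-D_j)^2 ,
\]
by summation by parts. Replacing $D$ by $D\bmod 2$ increases this by $\mathcal E(D)$.
\end{proof}

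Let $D=|\eta-\eta'|$, and let $\bar D_j$ be its average over the block $v+[2^j,2^{j+1})$. Let $\mathcal E_j$ be the part of $\mathcal E(D)$ that comes from pairs in blocks $j$ and $j+1$. Since $\lfloor k^2/4\rfloor\geq(|k|-1)_+^2/4$, we have $|\bar D_j-\bar D_{j+1}|\leq1+C\mathcal E_j^{1/2}$. Also $D(v)\leq\bar D_0+1$, and $\bar D_j=0$ once $2^j>n$. Thus
\[
D(v)\leq C\log n+C\sqrt{\mathcal E(D)\log n},\qquad |\tau|D(v)-2\mathcal E(D)\leq C(|\tau|+\tau^2)\log n .
\]
Apply the midpoint inequality with $f_1=\mu e^{\tau\eta(v)}$ and $f_2=\mu e^{-\tau\eta(v)}$, and with $f_3,f_4$ multiples of $\mu$. For an independent copy $\sH'$ of $\sH$, we get
\begin{equation}\label{e:laplace}
\bE\, e^{\tau(\sH(v)-\sH'(v))}\leq e^{C(|\tau|+\tau^2)\log n}.
\end{equation}
Given the superposition of the two matchings, $\sH(v)-\sH'(v)$ is a sum of $\mathcal N$ independent signs, where $\mathcal N$ counts the loops around $v$. The left side of \eqref{e:laplace} is therefore $\bE(\cosh\tau)^{\mathcal N}$. For $|\tau|\leq1$, Jensen's inequality bounds it by
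\[
\big(\bE(\cosh1)^{\mathcal N}\big)^{\log\cosh\tau/\log\cosh1}\leq e^{C\tau^2\log n}.
\]
So this bound holds for all $\tau$, and Jensen's inequality in $\sH'$ proves the theorem. \qed

\subsection{Proof of Proposition \ref{p:exchange}}
The following sign rule is a form of the positivity of boundary measurements \cite{Po}. Take a connected plane bipartite graph with nonnegative weights and Kasteleyn signs $k_e$, so that the signs around a bounded face of length $2j$ have product $(-1)^{j+1}$. Assume that its Kasteleyn matrix $K$ is invertible. Walk around the outer face, keeping it on the right, and list the vertices met as $u_1,u_2,\dots$, with repetitions. Define signs by $\epsilon_i\epsilon_{i+1}=\pm k_{u_iu_{i+1}}$, with the plus sign when $u_i$ is black. For $u_i$ black and $u_j$ white, put $\cA(i,j)=\epsilon_i\epsilon_jK^{-1}(u_i,u_j)$.

\begin{lem}\label{l:sign}
Each minor of $\cA$ of order one or two is zero or has the sign of the corresponding minor of $[1/(j-i)]$.
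\end{lem}

\begin{proof}
Pair the row and column indices by non-crossing arcs in the outer face. Giving the arc $(i,j)$ the sign $\epsilon_i\epsilon_j\operatorname{sgn}(j-i)$ preserves the face condition. By Kasteleyn's theorem, the coefficient of the product of the arc weights in the new determinant is zero or has the sign of $\det K$. This coefficient is $\det K$ times the minor times $\prod\operatorname{sgn}(j-i)$. By Cauchy's formula, the minor of $[1/(j-i)]$ for a non-crossing pairing has the sign $\prod\operatorname{sgn}(j-i)$.
\end{proof}

Let $x_i<y_i$ be the end sites of $I_i$. The ratio $\Delta(\eta)\Delta(\eta+\one_{I_1}+\one_{I_2})/\Delta(\eta+\one_{I_1})\Delta(\eta+\one_{I_2})$ equals
\begin{equation}\label{e:cross}
1-\frac{(x_1-y_1)(x_2-y_2)}{(x_1-y_2)(x_2-y_1)}.
\end{equation}
It is at least $1$ for disjoint intervals. This settles the case where the intervals lie above different components of $G_\eta$. We may therefore replace $G_\eta$ by one component.

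\emph{Step 1: a conservation law.} Use the Kasteleyn operator $Kf(s)=f(s)-f(s_l)-f(s_r)$, so that $gK(s)=g(s)-g(s_L)-g(s_R)$. Let $K^{-1}$ be the inverse of its restriction to $G_\eta$. For a hole $x$ and a particle $y$, put $f=K^{-1}(\cdot,w_y)$ and $g=K^{-1}(b_x,\cdot)$, both extended by zero. Write $x_s$ for the abscissa of a site and $d_s=-t$ for its depth. Direct computation gives
\[
K\big[x_sf(s)+d_sf(s_l)\big]=x_s\,Kf(s)+(d_s+1)\,Kf(s_l).
\]
Pairing this with $g$ yields
\[
(x-y)K^{-1}(b_x,w_y)=\sum_{s:\,d_s>0}d_s\big[Kf(s)\,g(s_R)-gK(s)\,f(s_l)\big].
\]
Call $s$ \emph{complete} if both $b_s$ and $w_s$ lie in $G_\eta$. The bracket vanishes at complete sites, and in general it equals
\[
f(s)g(s_R)-f(s_l)g(s)+f(s_l)g(s_L)-f(s_r)g(s_R).
\]
The last two terms are $f(\text{bottom})g(\text{top})$ at the two endpoints of $s$. They cancel at a vertex whose left and right sites are both incomplete.

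Consider a vertex below the row with exactly one complete side, whose bottom black and top white triangles lie in $G_\eta$. Join these two triangles by a new edge of weight $0$ and sign $-1$. This creates a quadrilateral satisfying the face condition, and the other side of the new edge borders the outer face. Mark that side. If $b_s$ is present and $w_s$ is not, mark the right side of the edge $b_sw_{s_R}$. If $w_s$ is present and $b_s$ is not, mark the left side of the edge $b_{s_l}w_s$. Here $d_s>0$, we only mark edges that exist, and edges are directed from black to white. Every marked side borders the outer face within a hexagon centered below the row. We obtain
\[
(x-y)K^{-1}(b_x,w_y)=\sum_{e}o_e\,d_e\,f(b_e)\,g(w_e),
\]
where the sum is over marked sides, $d_e>0$, and $o_e$ is $+1$ for a right side and $-1$ for a left side. All marked edges have sign $-1$. So if $e$ is traversed between the black index $i_e$ and the white index $j_e$, then $o_e=-\epsilon_{i_e}\epsilon_{j_e}$.

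\emph{Step 2: signs.} The boundary walk passes over $I_i$ from an index $Y_i$ at $w_{y_i}$ to an index $X_i>Y_i$ at $b_{x_i}$; we start the walk outside these two arcs. No marked side lies on either arc. Put $\cA_{ik}=\cA(X_i,Y_k)$ and $B_{ik}=(x_i-y_k)\cA_{ik}$. By Step 1,
\[
B_{ik}=-\sum_ed_e\,\cA(X_i,j_e)\,\cA(i_e,Y_k).
\]
Expand $\det B$ by the Cauchy--Binet formula. Let $z,z'$ be the positions of two marked sides along the walk. By Lemma \ref{l:sign}, their term is zero or has the sign of
\[
\frac{(X_2-X_1)(Y_2-Y_1)(z-z')^2}{\prod_{i}(z-X_i)(z-Y_i)(z'-X_i)(z'-Y_i)} .
\]
The denominator is positive. So $\det B\geq0$ for disjoint intervals and $\det B\leq0$ for nested ones. In both cases $\det B/(x_1-y_2)(x_2-y_1)\leq0$. This says precisely that $\det[\cA_{ik}]$ is at most $\cA_{11}\cA_{22}$ times \eqref{e:cross}.

By Lemma \ref{l:sign}, both $\det[\cA_{ik}]$ and $\cA_{11}\cA_{22}$ are nonnegative. Deleting $b_{x_i}$ and $w_{y_i}$ amounts to raising $I_i$, and these vertices lie on the outer face. So Jacobi's formula for minors gives
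\[
|\cA_{ii}|=\frac{Z_-(\eta+\one_{I_i})}{Z_-(\eta)},\qquad\det[\cA_{ik}]=\frac{Z_-(\eta+\one_{I_1}+\one_{I_2})}{Z_-(\eta)} .
\]
This proves the proposition. \qed

\section{Complex Burgers Equation}\label{s:burgers}

For a smooth function $E$ with slopes in $\cT$, put
\[
\cL E=\sum_a\cot\big(\pi p_a(\nabla E)\big)\,\partial_{e_a}^2E=-\frac1\pi\operatorname{div}\nabla\sigma(\nabla E).
\]
The \emph{complex slope} of $\xi\in\cT$ is the point $\zeta$ of the upper half plane with $\arg\zeta=\pi p_2$ and $\arg(1-\zeta)=-\pi p_3$. Put $S_a=\sin\pi p_a$ and $S=S_1S_2S_3$. The \emph{natural coordinates} of $y=(x,t)$ at slope $\xi$ are
\[
X+iT=S_1\big(x+t(\zeta-1)\big),\qquad\text{where } S_1=\frac{\Im\zeta}{|\zeta(1-\zeta)|},\quad T=S_2S_3\,t .
\]
They send $e_a$ to $S_a\omega_a$, with $\omega_1=-1$, $\omega_2=e^{-i\pi p_3}$, $\omega_3=e^{i\pi p_2}$. A lattice cell then has area $S$ and diameter at most $2$. Once $\xi$ is fixed, the norm $|y|_\xi$, the balls $B_r$ and the derivatives $\rD^k$ refer to these coordinates.

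\begin{lem}\label{l:normal}
There is a small $c_0>0$ with the following property. Let $\xi\in\cT$ and $E=\xi\cdot y+\phi$, with $|\rD\phi|\leq2c_0$. Then $\nabla E\in\cT$. Its complex slope is $\Re\zeta+\hat\zeta\Im\zeta$, where $\rD\phi\mapsto\hat\zeta$ is a diffeomorphism onto a neighborhood of $i$, and
\[
\cL E=S\sum a^{ij}(\rD\phi)\,\rD_{ij}\phi,\qquad a(0)=\mathrm{Id}.
\]
The derivatives of $a$, of this diffeomorphism and of its inverse are bounded uniformly in $\xi$. If $p_1\geq1/4$, then $|\rD(\xi\cdot y)|\leq C$ and $\partial_X(\xi\cdot y)\geq1/\pi$.
\end{lem}

\begin{proof}
Write $z=\Re\zeta+\hat z\Im\zeta$. Testing on $y=e_2,e_3$ shows that the slope $\xi'$ corresponding to $\hat\zeta$ satisfies
\[
(\xi'-\xi)\cdot y=\frac1\pi\Im\int\frac{x+t(z-1)}{z(1-z)}\,dz=\frac1\pi\Im\int_i^{\hat\zeta}(X+\hat zT)\frac{|\zeta(1-\zeta)|}{z(1-z)}\,d\hat z .
\]
The last fraction is holomorphic and bounded for $|\hat z-i|\leq1/2$, and has modulus one at $i$. So the inverse function theorem applies uniformly. By the cotangent formula, $\sum\cot(\pi p_a)\partial_{e_a}^2$ is $S$ times the Laplacian in the natural coordinates. At slope $\xi'$ this operator is $S(\partial_T-\hat\zeta\partial_X)(\partial_T-\overline{\hat\zeta}\partial_X)/\Im\hat\zeta$. Finally, $\xi\cdot y$ has $X$-derivative $(p_2+p_3)/S_1$ and $T$-derivative $\big(p_3/S_3-\cos(\pi p_2)(p_2+p_3)/S_1\big)/S_2$. Both are bounded when $p_1\geq1/4$.
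\end{proof}

\begin{lem}\label{l:cont}
\begin{enumerate}
\item Let $E$ be smooth on the closure of an open set $U\subset\sR$, with slopes in $\cT$ and $\cL E>0$. If $E\leq H^*$ on $\partial U$, then $E\leq H^*$ on $U$. The same holds with all inequalities reversed.
\item There is $c_1>0$ with the following property. Suppose $\xi\in\cT$ and $z+B_r\subset\sR$, and that $\phi(y)=H^*(z+y)-H^*(z)-\xi\cdot y$ satisfies $|\phi|\leq c_1r$ on $B_r$. Then on $B_{r/4}$ the function $\phi$ is smooth, $|\rD\phi|\leq c_0/4$ and $|\rD^k\phi|\leq C_kr^{1-k}$.
\end{enumerate}
\end{lem}

\begin{proof}
On $U'=\{E>H^*\}$, concavity gives
\[
\int_{U'}\big(\sigma(\nabla H^*)-\sigma(\nabla E)\big)\leq\pi\int_{U'}(H^*-E)\,\cL E .
\]
The right side is negative unless $U'$ is empty, and then replacing $H^*$ by $E$ on $U'$ would increase the entropy. This proves (1).

For (2) we use \cite[Theorem 1.1]{Sa}. Let $F(M,p)$ be nondecreasing in $M$, with $F(0,0)=0$, and let it be $C^2$ and uniformly elliptic for $|M|,|p|\leq\delta$. The theorem says that a viscosity solution of $F=0$ on the unit ball, with sufficiently small supremum, has $C^{2,\alpha}$ norm at most $\delta$ on the half ball. The smallness needed depends only on $\delta$, the ellipticity and the $C^2$ bounds. By (1), this applies to $\phi(r\,\cdot)/r$, with $F=\sum a^{ij}(p)M_{ij}$ multiplied by a cutoff in $p$. Schauder estimates give the higher derivatives.
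\end{proof}

Let $\mathfrak L$ be the open set on which $H^*$ is smooth with slope in $\cT$. There its complex slope satisfies the Burgers equation $\partial_t\zeta=(\zeta-1)\partial_x\zeta$ \cite[Theorem 1]{KO}. Call $g$ \emph{holomorphic} if $\partial_tg=(\zeta-1)\partial_xg$. The linearization of $\cL$ at $H^*$ is $\cL'=\sum_a\partial_{e_a}\cot(\pi p_a)\partial_{e_a}$. Its coefficient matrix has determinant one, so it is the Laplacian of this conformal structure and annihilates holomorphic functions.

\begin{lem}\label{l:scale}
There are functions $N:\sR\to[0,Cn]$ and $\psi:\sR\to[0,C\log^2n]$ with the following properties.
\begin{enumerate}
\item Under the hypothesis of Lemma \ref{l:cont}(2), $N(z)\geq cr$.
\item Suppose $N=N(z)\geq C$, and use natural coordinates at $\nabla H^*(z)$. Then $z+B_{N/2}\subset\mathfrak L$. On $z+B_{cN}$ we have $|\rD^kH^*|\leq C_kN^{1-k}$ for $k\geq2$. On this ball there is a smooth $\tilde\psi\geq\psi$, with $\tilde\psi(z)-\psi(z)$ as small as we wish, such that
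\[
\cL'\tilde\psi\leq-cSN^{-2},\qquad|\rD^k\tilde\psi|\leq C_kN^{-k}\log n\quad(k\geq1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $y\in\mathfrak L$ and $b\neq y$ put
\[
N_b(y)=\frac{|y-b|_{\nabla H^*(y)}}{d_b(y)^2},\qquad d_b(y)=\bigg|\frac{\zeta(y)-\zeta(b)}{\zeta(y)-\overline{\zeta(b)}}\bigg|,
\]
with $d_b=1$ if $b\notin\mathfrak L$. Let $N=\inf_bN_b$ on $\mathfrak L$, and $N=0$ elsewhere. Let $\psi=\chi(\log\max(N,1))$, where $\chi(s)=s(4\log n-s)$.

In the situation of (1), $d_b(z)\leq C|z-b|/r$ for $|z-b|\leq r/4$. Hence $N_b(z)\geq cr$ for every $b$.

For (2), the definition shows that $b\in\mathfrak L$ and $d_b(z)^2\leq|z-b|/N$ whenever $|z-b|<N$. By Lemma \ref{l:normal}, Lemma \ref{l:cont}(2) applies on a ball of radius $cN$. This gives the derivative bounds, and also $d_b(z)\leq C|z-b|/N$. Choose $b$ with $N_b(z)$ close to $N$. Then $|z-b|\leq2Nd_b(z)^2$, so $|z-b|\asymp N$ and $d_b(z)\geq c$. On a smaller ball of radius $cN$ we therefore have $N_b\asymp N$ and $|\rD^k\log N_b|\leq C_kN^{-k}$. Take $\tilde\psi=\chi(\log N_b)$.

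The function $x-x_b+(t-t_b)(\zeta-1)$ is holomorphic. So $N_b$ is $\Im\zeta$ times the modulus of a nonvanishing holomorphic function, and
\[
\cL'\log N_b=\cL'\log\Im\zeta\leq-cS|\rD\hat\zeta|^2 .
\]
Also $|\rD\log N_b|\geq c/N-C|\rD\hat\zeta|$. Since $\chi'\geq1$ and $\chi''=-2$ in the relevant range,
\[
\cL'\tilde\psi\leq-cS\big(|\rD\hat\zeta|^2+|\rD\log N_b|^2\big)\leq-cSN^{-2}.\qedhere
\]
\end{proof}

\section{Weighted Non-intersecting Bernoulli Bridges}\label{s:bridges}

The next proposition says that $m$ is a subsolution of $\cL$, up to an error $\Lambda=C\log^2n$.

\begin{prop}\label{p:barrier}
Let $\xi\in\cT$ satisfy $p_1\geq1/4$ and $\min p_a\geq n^{-2}$, and let $r\leq n^2$. On a ball $B_{2r}$ with any center, let $E=\xi\cdot y+\phi$ satisfy
\[
\cL E\leq0,\qquad|\rD\phi|\leq c_0/2,\qquad|\rD^k\phi|\leq r^{1-k}\quad(2\leq k\leq6).
\]
Let $Q=\{t_-\leq t\leq t_+,\ j_-\leq E\leq j_+\}$ be a box contained in $B_r$. Let $u$ be continuous on $Q$, with $u\leq E$ on $\partial Q$. Suppose that the set $\{u>j_-\}$ lies in the interior of $\sR$, and that $u=m$ on it. Then $u\leq E+\Lambda$ on $Q$.
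\end{prop}

We need two lemmas. The first is a consequence of the Gantmacher--Krein theorem \cite{Pi}: a square matrix with positive minors has simple positive eigenvalues, and the eigenvector of the $(j+1)$st largest has exactly $j$ sign changes.

\begin{lem}\label{l:osc}
Let $V,W$ be matrices of the same size, with $d$ columns and nonnegative $d\times d$ minors. Split the rows into the first $l$, denoted $L$, and the nonempty rest, denoted $R$. Put $Z_k=\sum_{|I\cap L|=k}\det V_I\det W_I$. Let $f=(f_L,f_R)$ lie in the column space of $V$ and have no zero entry. Suppose that $W^{\mathsf T}(f_L,-f_R)=0$, that $f_L$ has $j$ sign changes, and that $Z_j>0$. Then $Z_{j+1}\leq lZ_j$.
\end{lem}

\begin{proof}
Repeat the last row of $V$, and split the last row of $W$ into equal parts. This does not change the $Z_k$, so we may assume $|R|\geq d$. Multiplying $V$ and $W$ by $[e^{-(i-k)^2/\epsilon}]$ makes all maximal minors positive. The relation between $f$ and $W$ is restored by projecting $(f_L,-f_R)$ onto the new kernel and multiplying the rows of $V$ by factors close to $1$. By continuity we may thus assume that the maximal minors are positive.

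Put $M=V_L(W_R^{\mathsf T}V_R)^{-1}W_L^{\mathsf T}$. The Schur complement and Cauchy--Binet formulas give
\[
\det M_{A,B}=Z_0^{-1}\sum_{I\subset R}\det V_{A\cup I}\det W_{B\cup I}\geq0 .
\]
So $Z_k/Z_0$ is the $k$th elementary symmetric function of the eigenvalues of $M$. Moreover $Mf_L=f_L$. By Whitney's density theorem \cite{Pi}, we can approximate $M$ by matrices with positive minors, and we rescale their rows so that they fix $f_L$. Their $(j+1)$st eigenvalue is then $1$. Every product of $j+1$ eigenvalues contains one that is at most $1$, and the inequality follows.
\end{proof}

Let $\theta=\xi\cdot y+\phi$, with $|\rD^k\phi|\leq c_0$ for $1\leq k\leq6$. At a site $s$, put $p_2(s)=\theta(s_r)-\theta(s)$, $p_3(s)=\theta(s)-\theta(s_l)$ and $p_1(s)=1-p_2(s)-p_3(s)$. These numbers are positive. Give the steps into $s$ from $s_l$ and from $s_r$ the weights
\begin{equation}\label{e:weights}
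\alpha(s)=\frac{\sin\pi p_2(s)}{\sin\pi p_1(s)},\qquad\beta(s)=\frac{\sin\pi p_3(s)}{\sin\pi p_1(s)} .
\end{equation}
Then $f=\sin\pi\theta$ satisfies $f(s)=\alpha(s)f(s_l)+\beta(s)f(s_r)$. Raising the height at a vertex multiplies the weight of a family of walks by
\[
q=\frac{\beta(\text{left})\,\alpha(\text{top})}{\alpha(\text{right})\,\beta(\text{top})} .
\]

\begin{lem}\label{l:face}
With suprema taken over the ball of radius $3$ around the vertex,
\[
|\log q+\pi\cL\theta|\leq CS\Big(\|\rD^2\phi\|^2+\sum_{k=3}^6\|\rD^k\phi\|\Big).
\]
If $p_1\geq1/4$, then $\alpha/\beta=(S_2/S_3)e^{O(S_1)}$.
\end{lem}

\begin{proof}
The six sites that enter $q$ are the corners and midpoints of a triangle with sides $2e_1,2e_3,2e_2$. For each half of the side $2e_a$, let $u$ be the average of $\partial_{\omega_a}\phi$ along it, and consider
\[
g(p_a,u)=\frac{\sin\pi(p_a+S_au)}{S_a}=\cos(\pi S_au)+\cos(\pi p_a)\frac{\sin(\pi S_au)}{S_a}.
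\]
Then $q$ is the product, over the three sides, of $g$ on the first half divided by $g$ on the second half. The function $g$ is smooth for all real $p_a$, and it is close to $1$.

Fix $\phi$ as a function of $(X,T)$, and regard $\log q+\pi\cL\theta$ as a smooth function of $(p_2,p_3)\in\mathbb R^2$. In its Taylor expansion at the vertex, the terms of first order in $\rD^2\phi$ cancel. So its $C^3$ norm is at most $C$ times the bracket in the lemma. When $S_a=0$, the side $2e_a$ collapses and the other two sides coincide with opposite orientations, so both $\log q$ and $\cL\theta$ vanish. The zero set of $S$ consists of lines, at most three of which meet at a point. A function vanishing on this set is bounded by $C|S|$ times its $C^3$ norm. This proves the first claim.

For the second, $p_2,p_3=O(S_1)$ and $|\omega_2-\omega_3|=O(S_1)$. So the two values of $g$ in $\alpha/\beta$ differ by $O(S_1)$.
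\end{proof}

\begin{proof}[Proof of Proposition \ref{p:barrier}]
Since $m$ is nondecreasing in $x$, we have $u\leq j_+$. It suffices to bound $m(v)-E(v)$ at a vertex $v\in Q$ with $u(v)>E(v)+\log^2n$. For such a vertex $E(v)\leq j_+-\log^2n$, so $r$ is large. Place $v$ at the origin, and round $t_\pm$ inward to integers.

\emph{Step 1: the bridges.} Fix a large constant $K$, and a smooth function $\chi$ that increases from $0$ at $-1$ to $1$ at $1$. Put
\[
\Theta=\chi\Big(\frac{X-3K}{\sqrt{K^2+T^2}}\Big),\qquad\text{so that}\quad|\rD^k\Theta|\leq C_k(K+|y|)^{-k}.
\]
Use $\theta=E$ for $t\leq0$ and $\theta^*=E+\Theta$ for $t\geq0$. After adding a tiny constant, neither takes an integer value at a site. Put $i_\pm=\lfloor j_\pm\rfloor-3$ and $d=i_+-i_-$. Keep the sites between the \emph{walls} given by $i_-<\theta<i_+$ and $i_-<\theta^*<i_++1$. In each row, $f=\sin\pi\theta$ has $d$ nodal intervals, meaning maximal intervals of constant sign, and $f^*=\sin\pi\theta^*$ has $d+1$.

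Use the weights \eqref{e:weights}, computed from $\theta$ below row $0$ and from $\theta^*$ above it. For each site $s$, at least one of $s_l,s_r$ has the same integer part of $\theta$, or of $\theta^*$, as $s$. If the other lies beyond a wall, we rescale the remaining step so that the linear relation still holds. The rows of $f$, and those of $f^*$, are then related by nonnegative bidiagonal transfer matrices.

On row $0$ we have $f^*=f$ for $X\leq2K$ and $f^*=-f$ for $X\geq4K$. Let $\Sigma$ be a union of $O(K)$ consecutive nodal intervals of $f$, to the right of $v$, which covers $2K\leq X\leq4K$. Since $\theta$ grows by at most $4/5$ per site, one of these intervals has at least two sites. Choose a \emph{junction} inside it. This splits the row into $L$ and $R$. Put $\tilde f=(f_L,-f_R)$, and let $j$ be the number of sign changes of $f_L$.

On $\Sigma$, the functions $\tilde f$ and $f^*$ have the same number of nodal intervals, with the same signs. Hence $f^*=\Gamma\tilde f$ for a matrix $\Gamma$ that is the identity off $\Sigma$, and on $\Sigma$ has one positive rank one block for each pair of corresponding intervals. All minors of $\Gamma$ are nonnegative.

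Let the columns of $V$ be the restrictions of $|f|$ to the nodal intervals of row $t_-$, transferred to row $0$. For each of the $d$ sign changes of $f^*$ in row $t_+$, take a positive combination of the evaluations at the two adjacent sites that annihilates $f^*$. Let $W^{\mathsf T}$ be $\Gamma$, followed by the transfer to row $t_+$, followed by these functionals.

By the Cauchy--Binet formula, the quantity $Z_k$ of Lemma \ref{l:osc} is the total weight of certain families of $d$ non-intersecting walks. They start one in each nodal interval, are moved by $\Gamma$ within $\Sigma$ at time $0$, and end next to the sign changes of $f^*$. Just before the move by $\Gamma$, they have $k$ particles in $L$. We have $Z_j>0$: omit the $(j+1)$st nodal interval of $f^*$ in the last row, and trace a walk backward from the appropriate end of each of the others, staying in its nodal region. Lemma \ref{l:osc} gives
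\begin{equation}\label{e:ratio}
Z_{j+1}\leq n^CZ_j .
\end{equation}

Next we bound the factors $q$, computed from the unmodified weights. Since $\cL E\leq0$, Lemmas \ref{l:normal} and \ref{l:face} give
\[
\log q\geq-CS\big((K+|y|)^{-2}+r^{-2}\big).
\]
The only exceptions are $O(K/S_1)$ vertices of row $0$ near $\Sigma$, where there is an additional error $O(S_1)$. A unit ball contains $O(1/S)$ vertices. Therefore
\begin{equation}\label{e:faces}
\sum(\log q)_-\leq C\log n .
\end{equation}

\emph{Step 2: exchanging a loop.} Given a family counted by $Z_j$, let $\sH'$ be $i_-$ plus the number of particles to the left of a vertex. Away from $\Sigma$ this is a height function. It satisfies $\sH'\geq i_-$ everywhere. Within bounded lattice distance of the first row, the last row or the right wall, it satisfies $\sH'\geq E-C$. On the segment from $v$ to the right end of $\Sigma$, both of its values are at most $E(v)+CK$.

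By Theorem \ref{t:fluct} there is an integer $\Lambda_0=C\log n$ such that $\max|\sH-m|\leq\Lambda_0$ with probability at least $1/2$. Let $\mathcal G$ be the event that $\sH\leq m+\Lambda_0$ everywhere. Let $k\geq k_0=\lceil E(v)\rceil+3\Lambda_0$, and take $\sH\in\mathcal G$ with $\sH(v)=k+1$.

The function $\sH-2\Lambda_0-\sH'$ is positive on the segment above. It is negative near the right wall, and near the boundary of $\{u>j_-\}$ as a subset of the plane. Take the component of its positive set that contains the segment, and fill in the holes to get a set $\mathsf A$. This set lies in the interior of $\sR$ and away from the walls and the end rows. Along each edge leaving $\mathsf A$, the function drops from $1$ to $0$. So $\sH-\one_{\mathsf A}$ and $\sH'+\one_{\mathsf A}$ are again valid configurations: their increments along these edges are interchanged.

The first lies in $\mathcal G$ and has height $k$ at $v$. The second is counted by $Z_{j+1}$, and its weight is that of $\sH'$ times $\prod_{\mathsf A}q$. This product is at least $n^{-C}$ by \eqref{e:faces}. The boundary of $\mathsf A$ is one of at most $n$ loops around $v$ in the superposition of the two matchings, and the exchange does not alter the superposition. So the map is at most $n$-to-one. With \eqref{e:ratio}, we obtain
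\[
\bP\big(\mathcal G,\ \sH(v)=k+1\big)\leq n^C\,\bP\big(\mathcal G,\ \sH(v)=k\big)\qquad(k\geq k_0).
\]

\emph{Step 3: conclusion.} Suppose $h=m(v)-k_0\geq\Lambda_0$. Some $k$ within $\Lambda_0$ of $m(v)$ has $\bP(\mathcal G,\sH(v)=k)\geq1/n$. Iterating the last inequality gives $\bP(\sH(v)=k_0)\geq n^{-Ch}$. By Theorem \ref{t:fluct}, this probability is at most $e^{-ch^2/\log n}$. Hence $h\leq C\log^2n$.
\end{proof}

\section{Concentration Around the Limit Shape}\label{s:mean}

By reflection it suffices to prove $m-H^*\leq C\log^5n$. We choose small constants $\epsilon_1$ and $\epsilon$, and then large constants $C_1$ and $C_2$, in this order. Put
\[
A=C_1\log^2n,\qquad L=C_2A\log^2n,\qquad\delta=1+A\sup\psi .
\]
Thus $\delta/L$ and $\Lambda/L$ are as small as we wish.

\subsection{Doubling the Variables}
Put $\ell(y)=\max_{\xi\in\overline\cT}\xi\cdot y$. Along a segment in $\sR$ with displacement $y$, an admissible function increases by at most $\ell(y)$. Recall that $m=H^*$ on $\partial\sR$. So if a broken line in $\sR$ from $z'$ to $z$, with steps $y_i$, meets $\partial\sR$, then
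\begin{equation}\label{e:touch}
m(z)-H^*(z')\leq\sum\ell(y_i).
\end{equation}
Define
\[
\Psi(y)=\max_{\xi\in\cT}\Big(\xi\cdot y+L\sum_a\log p_a\Big),
\]
so that $-CL\log n\leq\Psi(y)$ for $|y|\leq Cn$, and $\Psi(0)\leq0$. For pairs of points joined by a segment in $\sR$, put
\[
J(z_1,z_2)=m(z_1)-H^*(z_2)-\Psi(z_1-z_2)-A\psi(z_2).
\]
Taking $z_1=z_2$, we see that it suffices to prove $\sup J\leq CL\log n$. Suppose that this fails for a large $C$, and fix a pair at which $J$ is within $1$ of its supremum. Then $M=m(z_1)-H^*(z_2)\geq100L$.

Let $\xi$ attain the maximum in $\Psi(z_1-z_2)$. Then
\begin{equation}\label{e:disp}
z_1-z_2=-L\sum_ae_a/p_a ,
\end{equation}
and so $\min p_a\geq c/n$. By symmetry we may assume $p_1\geq1/3$. Describe a point $y$ by $t$ and $\sx=\xi\cdot y$, and put
\[
t_*=\frac{p_2+p_3}{p_2p_3},\qquad\|y\|=|\sx|+2|t|/t_* .
\]
If $y=y_2e_2+y_3e_3$, then $|p_2y_2|+|p_3y_3|\leq\|y\|$. For $\|y\|\leq L/4$ we have
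\begin{equation}\label{e:Psi}
\Psi(z_1-z_2+y)\leq\Psi(z_1-z_2)+\sx+\|y\|^2/L,\qquad\ell\big(\tfrac12(z_1-z_2)+y\big)\leq2L .
\end{equation}
For the first bound, drop the constraint $\sum p_a=1$ from the maximum, and use $-\log(1-s)-s\leq s^2$ for $|s|\leq1/2$. For the second, the vector is $\sum c_ae_a$ with all $c_a\leq0$ and $c_1=-L/2p_1$, and $\ell(\sum c_ae_a)=\max c_a-c_1$.

We now truncate $m$ and $H^*$ to keep the boundary out of the argument. Let $z_0$ be the midpoint of $z_1$ and $z_2$. Let $\cO$ be the set of $y$ such that
\[
z_0+y\in\sR,\qquad m(z_0+y)>m(z_1)-M/10,\qquad H^*(z_0+y)<H^*(z_2)+M/10 .
\]
It is open, and it contains $0$ by \eqref{e:Psi}. For $y\in\cO$, put
\[
u(y)=\max\big(m(z_1+y)-m(z_1),\,-M/3\big)
\]
if the segment $[z_0+y,z_1+y]$ lies in $\sR$, and $u(y)=-M/3$ otherwise. Similarly, put
\[
w(y)=\min\big(H^*(z_2+y)-H^*(z_2),\,M/3\big)
\]
if $[z_2+y,z_0+y]$ lies in $\sR$, and $w(y)=M/3$ otherwise. By \eqref{e:touch} and \eqref{e:Psi}, the truncation takes effect before such a segment meets $\partial\sR$. So $u$ and $w$ are admissible on $\cO$. Where they are not truncated, they are translates of $m$ and $H^*$ at interior points of $\sR$.

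\begin{lem}\label{l:pair}
Suppose $[y,y']\subset\cO$, $\|y-y'\|\leq L/4$, $u(y)>-M/3$ and $w(y')<M/3$. Then
\begin{equation}\label{e:pair}
u(y)-w(y')\leq\sx-\sx'+\|y-y'\|^2/L+\delta .
\end{equation}
If also $u(y)\geq-L$ and $w(y')\leq L$, then $\cO$ contains every $y''$ with $\|y''-y\|,\|y''-y'\|\leq L/4$.
\end{lem}

\begin{proof}
Slide $y''$ from $y$ to $y'$. By \eqref{e:touch} and the definition of $\cO$, the segment $[z_0+y'',z_1+y]$ never meets $\partial\sR$. So the broken line through $z_2+y'$, $z_0+y''$, $z_1+y$ lies in $\sR$ when $y''=y'$. Now move $y''$ within the convex set in the statement. The broken line still cannot meet $\partial\sR$, because $m(z_1+y)-H^*(z_2+y')>M/3>4L$. With \eqref{e:Psi}, this proves the second claim. For $y''=(y+y')/2$ the line is straight. Then $J(z_1+y,z_2+y')\leq J(z_1,z_2)+1$ and \eqref{e:Psi} give \eqref{e:pair}.
\end{proof}

\begin{prop}\label{p:flat}
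There is a slope $\xi'$, with $p_1'=p_1$ and $p_a'\asymp p_a$, such that the natural ball $B_{cL}$ at $\xi'$ lies in $\cO$, and $|w-\xi'\cdot y|\leq c_1cL$ on it. The constant $c$ depends only on $\epsilon_1$ and $\epsilon$.
\end{prop}

Given this, we can finish the proof.

\begin{proof}[Proof of Theorem \ref{t:mean}]
By Proposition \ref{p:flat} and Lemma \ref{l:scale}, $N=N(z_2)\geq cL$. The slope $\nabla H^*(z_2)$ has $p_1\geq1/4$, and its natural norm is comparable to that of $\xi'$. We use its natural coordinates. By \eqref{e:disp}, $|z_1-z_2|\leq CL$.

Put $r=c_2N$, with $c_2$ small. If $N\geq C_3L$ for a large constant $C_3$, then all segments $[z_2+y,z_1+y]$ with $y\in B_{2r}$ lie in $\mathfrak L$, and we redefine $u$ and $w$ on $B_{2r}$ without truncation. Otherwise, $B_{2r}$ lies in the ball of Proposition \ref{p:flat}. In both cases the choice of $(z_1,z_2)$ gives
\[
u(y)\leq w(y)+A\big(\tilde\psi(z_2+y)-\tilde\psi(z_2)\big)+2\qquad\text{on }B_{2r},
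\]
with $\tilde\psi$ from Lemma \ref{l:scale}. For small constants $c_3$ and $c_4$, put
\[
E(y)=w(y)+A\big(\tilde\psi(z_2+y)-\tilde\psi(z_2)\big)+c_3A\big(|y|^2/N^2-c_4\big).
\]
By Lemmas \ref{l:normal} and \ref{l:scale},
\[
\cL E/S\leq-cAN^{-2}+Cc_3AN^{-2}+CA^2N^{-3}\log^2n .
\]
This is negative when $c_3$ is small and $C_2$ is large. The derivative bounds of Proposition \ref{p:barrier} hold as well. Take the box $Q=\{|T|\leq cr,\ |E|\leq cr\}\subset B_r$. On $\partial Q$ we have $|y|^2/N^2\geq2c_4$, if $c_4$ is small, and so $u\leq E$ there. Proposition \ref{p:barrier}, applied after a translation, gives
\[
0=u(0)\leq E(0)+\Lambda=-c_3c_4A+\Lambda .
\]
This is false when $C_1$ is large. Hence $\sup J\leq CL\log n\leq C\log^5n$.
\end{proof}

\subsection{Proof of Proposition \ref{p:flat}}
When $p_2+p_3$ is small, a natural ball is much longer in time than a ball of $\|\cdot\|$. We first extend our control to this longer time, and then pass from a lower bound on $w$ to an upper bound. Put
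\[
r=\epsilon L,\qquad\kappa=r^2/L,\qquad\tau_0=\epsilon_1rt_*,\qquad\tau_1=\frac{\epsilon_1r}{p_2p_3}\geq\tau_0,\qquad\nu=C\epsilon_1^2\kappa .
\]
Our choice of constants gives $\nu\leq\kappa/100$ and $\delta+\Lambda\leq\nu/10$. Let $\pi_\pm(s)=s\pm8s^2/L$. In the coordinates $(\sx,t)$, define
\begin{align*}
a(t)&=\max\{g:\ u(g+s,t)\leq\pi_+(s)\text{ for all }|s|\leq r\},\\
b(t)&=\min\{g:\ w(g+s,t)\geq\pi_-(s)\text{ for all }|s|\leq r\}.
\end{align*}
Both conditions are monotone in $g$. We only consider $g$ within $r$ of a line whose $10r$-neighborhood in $\sx$ lies in $\cO$. For $|t|\leq\tau_0$ this line is $\sx=0$, by Lemma \ref{l:pair} with $y=y'=0$. Since $u$ and $w$ are admissible, $a$ and $b$ are $1$-Lipschitz. Since $u(0)=w(0)=0$, we have $a(0)\leq0\leq b(0)$.

\emph{Step 1: lateral bounds.} Call $g'$ a \emph{contact value} at time $t'$ if $w(g'+s',t')\leq\pi_-(s')$ for some $|s'|\leq r$. For example, $b(t')$ is one, and $0$ is one at time $0$. Suppose $|g-g'|\leq2\kappa$, $|t-t'|\leq\tau_0$ and $|s|\leq2r$. Then \eqref{e:pair} gives
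\begin{equation}\label{e:lateral}
u(g+s,t)\leq s+(g-g')+\frac2L\big(|s|+|g-g'|+2|t-t'|/t_*\big)^2+\delta ;
\end{equation}
this is trivial if $u$ is truncated there. The right side is at most $\pi_+(s)$ for $r\leq|s|\leq2r$. Taking $g=b(t)-2\delta$ and then $g=-\nu$, we also obtain
\[
a\geq b-\nu,\qquad\text{and}\qquad a(t)\geq-\nu\quad\text{for }|t|\leq\tau_0 .
\]
Each statement has a mirror image, in which $(u,a)$ and $(w,b)$ change roles and the signs are reversed. In particular, $b(t)\leq\nu$ for $|t|\leq\tau_0$.

\emph{Step 2: chords.} Let $\gamma$ be affine on $[t_1,t_2]\subset[-\tau_1,\tau_1]$, with $|\gamma'|\leq1/2t_*$. Suppose that each $\gamma(t)$ is within $\kappa$ of a contact value at some time within $\tau_0$ of $t$. We claim that
\begin{equation}\label{e:chord}
\gamma\leq a\ \text{ at }t_1,t_2\qquad\Longrightarrow\qquad a\geq\gamma-\nu\ \text{ on }[t_1,t_2].
\end{equation}
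The linear function $\sx-\gamma't$ has a slope $\xi'$ with $p_1'=p_1$, $p_2'=p_2+\gamma'\asymp p_2$ and $p_3'=p_3-\gamma'\asymp p_3$. Its natural time is $T\asymp p_2p_3t$. Put
\[
g(t)=\gamma(t)-\frac{C'}L(p_2p_3)^2(t-t_1)(t_2-t),\qquad E=\pi_+\big(\sx-g(t)\big).
\]
On a natural ball of radius $Cr$ we have $|\rD(E-\xi'\cdot y)|=O(\epsilon)$ and $|\rD^kE|=O(L^{1-k})$ for $k\geq2$. By Lemma \ref{l:normal}, $\cL E<0$ there if the constant $C'$ is large. Consider the box $\{t_1\leq t\leq t_2,\ |\sx-g(t)|\leq2r\}$. By Step 1 and the assumption at $t_1,t_2$, we have $u\leq E$ on its boundary. Proposition \ref{p:barrier} gives $u\leq E+\Lambda$ in the box. Hence $a\geq g-2\Lambda\geq\gamma-\nu$. The mirror image of \eqref{e:chord} follows in the same way from Lemma \ref{l:cont}(1).

\emph{Step 3: straightening.} Suppose that $a(t)\geq4\nu$ for some $0\leq t\leq\tau_0$. Apply \eqref{e:chord} to the line that equals $-\nu$ at time $-\tau_0$ and $4\nu$ at time $t$. This gives $a(0)>0$, which is false. Negative times and $b$ are treated in the same way. So $|a|,|b|\leq4\nu$ on $[-\tau_0,\tau_0]$.

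Let $\gamma_\tau$ and $\beta_\tau$ be the chords of $a$ and $b$ over $[-\tau,\tau]$. We claim that for $\tau_0\leq\tau\leq\tau_1$,
\begin{equation}\label{e:straight}
a-b\leq8\nu,\qquad|a-\gamma_\tau|\leq10\nu,\qquad|b-\gamma_\tau|\leq10\nu\qquad\text{on }[-\tau,\tau].
\end{equation}
This holds for $\tau=\tau_0$. Suppose that it holds up to some value, and let $\tau$ exceed that value by at most $1$. At the old times, apply Lemma \ref{l:pair} to the points where $u$ touches $\pi_+$ and $w$ touches $\pi_-$. It shows that the neighborhood we need still lies in $\cO$.

By the Lipschitz property, the four functions $a,b,\gamma_\tau,\beta_\tau$ are within $25\nu$ of one another on $[-\tau,\tau]$. Evaluating at $\pm\tau_0$ shows that the chords have slopes $O(\nu/\tau_0)$, which is less than $1/2t_*$. So Step 2 gives
\[
a\geq\gamma_\tau-\nu,\qquad b\leq\beta_\tau+\nu .
\]
At time $0$ this implies $\gamma_\tau(0)-\beta_\tau(0)\leq2\nu$. The left side is the average of $a-b$ at the two times $\pm\tau$, and $a-b\geq-\nu$. Hence $a-b\leq5\nu$ at both times. This applies to every new $\tau$, so it proves the first bound in \eqref{e:straight}. The other two follow from
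\[
\gamma_\tau-9\nu\leq a-8\nu\leq b\leq\beta_\tau+\nu\leq\gamma_\tau+2\nu .
\]

Let $\xi'$ be the slope associated with $\gamma_{\tau_1}$. By \eqref{e:straight} and the definition of $b$, the natural ball $B_{r_1}$ at $\xi'$, with $r_1=c\epsilon_1r$, lies in $\cO$. On this ball
\[
W=w-\xi'\cdot y+C\kappa\geq0,\qquad W(0)=C\kappa .
\]
Note that $\kappa/r_1=O(\epsilon/\epsilon_1)$.

\emph{Step 4: Serrin's argument.} Let $K$ be a large constant, and suppose that $W>K\kappa$ at a point of $B_{r_1/3}$. The component of $\{W>K\kappa\}$ containing this point reaches $\partial B_{r_1}$. If it contains a truncated point, this is because $w$ is nondecreasing in $x$. Otherwise it follows from Lemma \ref{l:cont}(1), applied to a small perturbation of an affine function. Rescale and rotate, so that the ball is the unit disk and $W\geq K\kappa$ on a curve from $B_{1/3}$ to the point $(0,1)$.

Let $V$ be a fixed smooth function with nonvanishing gradient, and let $\lambda$ be a large constant. By Lemma \ref{l:normal}, the function $\xi'\cdot y+cK\kappa(e^{\lambda V}-1)$ satisfies $\cL>0$, provided that $\epsilon$ is small in terms of $K$ and $\epsilon_1$. First take
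\[
V_\pm=\tfrac1{10}\pm X-18\big(T-\tfrac23\big)^2 .
\]
The sets $\{V_\pm>0\}$ lie in the band $|T-2/3|<1/4$. The first meets the unit circle only on the right, and the second only on the left. On the disk $B'$ of radius $1/30$ about $(0,2/3)$ we have $V_\pm\geq1/25$.

The curve crosses the band. So for each point of $B'$ off the curve, there is a sign for which its component in $\{V_\pm>0\}$ minus the curve does not reach the circle. Comparison on that component gives $W\geq cK\kappa$ on $B'$. Next take $V=1-|\varphi|^2$ outside $B'$, where $\varphi$ is an automorphism of the disk that sends $(0,2/3)$ to $0$. Comparison now gives $W(0)\geq cK\kappa$, which is false for large $K$.

Hence $0\leq W\leq K\kappa$ on $B_{r_1/3}$. For small $\epsilon$, this proves the proposition. \qed

\end{document}
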